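# Random walk on the uniform infinite causal triangulation: sharp resistance growth and the scaling limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the effective resistance from the root of the uniform infinite causal triangulation to distance $r$ is almost surely of order $\log^2 r$. The best previous bounds were of order $\log r$ and $e^{C\sqrt{\log r}}$. We then identify the scaling limit of simple random walk. On a time scale of order $r^2\log r$, its distance from the root converges to an explicit diffusion whose random environment is the limiting boundary-length process. In particular, the walk is logarithmically subdiffusive: it travels distance $\sqrt{n/\log n}$ in $n$ steps, and its return probability is of order $(\log n)/n$.

## 1. Introduction

Causal dynamical triangulations were introduced by Ambjørn and Loll [AL] as a model of Lorentzian quantum gravity. Diffusion is a standard probe of their geometry. In two dimensions the infinite-volume model is the uniform infinite causal triangulation (UICT).

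The vertices at distance $t$ from the root $\rho$ form a cycle, called *level* $t$, of length $Z_t$, with $Z_0=1$. Write $|v|$ for the level of a vertex $v$. Let $R(s,t)$ be the effective resistance between levels $s$ and $t$, and let $\mathcal C(s,t)=1/R(s,t)$. Let $(S_n)$ be simple random walk started at $\rho$, with transition matrix $P$.

### Previous results

Sisko, Yambartsev and Zohren ([SYZ1, Theorem 4.1], [SYZ2, Theorem 4.2]) proved that $L^r_s=Z_{\lfloor rs\rfloor}/r$ converges in law in $D[0,\infty)$ to the solution of
$$dL_s=2\,ds+\sqrt{2L_s}\,dB_s,\qquad L_0=0.\tag{1.1}$$

Durhuus, Jonsson and Wheater [DJW] proved that the volume growth exponent is $2$ and that the walk is recurrent. Recurrence follows by shorting every level, which gives a lower bound of order $\log r$ on $R(0,r)$.

Curien, Hutchcroft and Nachmias [CHN] proved, for causal maps and causal triangulations, that $R(0,r)\le e^{C\sqrt{\log r}}$. They deduced that $P^{2n}(\rho,\rho)=n^{-1+o(1)}$ and $|S_n|=n^{1/2+o(1)}$. They also showed that the diameter of level $r$ is at least $re^{-C\sqrt{\log r}}$, and that it is $o(r)$, with no rate. The metric scaling limit is therefore a half-line.

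To our knowledge, these are the best known estimates, and no scaling limit for the walk was known.

### New results

**Theorem 1.** There are constants $0<c<C<\infty$ such that almost surely, for all large $r$,
$$c\log^2r\le R(0,r)\le C\log^2r .$$

Given $L$, let $\mathbf Q^L$ be the law of the diffusion started at $0$ with generator
$$\mathcal L=\frac1{L_a}\frac{d}{da}\Big(L_a\frac d{da}\Big).$$
Its scale measure is $da/L_a$ and its speed measure is $L_a\,da$. Since $2L$ is a squared Bessel process of dimension four, $0$ is an entrance boundary and there is no explosion.

**Theorem 2.** There is a deterministic function $\beta$, with $c\log r\le\beta(r)\le C\log r$ for large $r$, with the following property. Let $\mathbf Q^r$ be the conditional law, given the triangulation, of
$$\big(r^{-1}|S_{\lfloor 6r^2\beta(r)\tau\rfloor}|\big)_{\tau\ge0}\in D[0,\infty).$$
Then $(L^r,\mathbf Q^r)$ converges in law to $(L,\mathbf Q^L)$.

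Jointly with this, for each $k$, the $k$-th Dirichlet eigenvalue of $6r^2\beta(r)(I-P)$ on $\{|v|<r\}$ converges to the $k$-th eigenvalue of $-\mathcal L$ on $(0,1)$ with a Dirichlet condition at $1$.

**Theorem 3.** The families $|S_n|\sqrt{(\log n)/n}$ and $P^{2n}(\rho,\rho)\,n/\log n$ are asymptotically tight in $(0,\infty)$. The diameter of level $r$ in the graph metric is $O_P(r/\sqrt{\log r})$.

Thus the radial approximation used in [DJW, GWZ], in which all levels are shorted, has the correct limiting generator but misses the time scale by a logarithm. We do not prove that $\beta(r)/\log r$ converges, and we do not claim that the diameter bound is sharp.

### Method

Adding one random strip perturbs the uniform measure on the boundary by a centred noise. The electrical cost of this noise is governed by the entropy of boundary length relative to harmonic measure. The same step also dissipates energy near the boundary.

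The main observation is that this entropy is controlled by the *square root* of the dissipated energy. This comes from the classical identity behind M. Riesz's theorem that a positive function with integrable conjugate lies in $L\log L$ [Z, Chapter VII]. It closes the recursion and shows that a level of length $Z$ adds resistance $O((\log Z)/Z)$ (§3).

A test function built from the noise gives the matching lower bound (§4), and Theorem 1 follows (§5). A homogenization argument in the spirit of [DM] (§6) then leads to convergence of the Green function (§7).

**Notation.** The energy of a function on a graph is $\mathcal E(f)=\sum_e(\nabla f(e))^2$. The Dirichlet integral on a surface is $\mathcal D(f)=\int|\nabla f|^2$. A subscript restricts the domain. "Whp" means with probability tending to one, and $Y_r=O_P(a_r)$ means that $Y_r/a_r$ is tight.

## 2. Preliminaries

### 2.1 Annuli and bricks

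A *strip* between a lower cycle $\mathbb Z/m$ and an upper cycle $\mathbb Z/n$ has two types of triangles. There are $m$ of type U, with an edge on the lower cycle, and $n$ of type D, with an edge on the upper cycle.

For a *profile* $z=(z_0,\dots,z_h)$ of positive integers, the annulus $A(z)$ has cycles of these lengths, joined by independent uniform strips. The law of each strip is invariant under rotating either cycle. Turning $A(z)$ upside down reverses the profile.

Cut $A(z)$ along the path from vertex $0$ of level $0$ that always takes the rightmost upward edge. This gives the *brick* $B(z)$, whose level $t$ is $\{0,\dots,z_t\}$. Its strips are independent. With $m=z_t$ and $n=z_{t+1}$, strip $t$ is the word
$$\mathrm U\mathrm D^{\xi_1}\,\mathrm U\mathrm D^{\xi_2}\cdots\mathrm U\mathrm D^{\xi_m},$$
where $(\xi_i)$ is uniform among nonnegative integer vectors with sum $n$.

Call $z$ *tame* if $z_{t+1}/z_t\in[1/2,2]$ for all $t$. The $\xi_i$ are exchangeable, and for tame profiles they satisfy $\mathbb P(\xi_i\ge k)\le C(4/5)^k$.

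A *GW brick* of size $(m,h)$ starts from $z_0=m$ and has $h$ strips built from independent $\xi_i$ with $\mathbb P(\xi_i=k)=2^{-k-1}$. Given its profile, it has the law of $B(z)$. Gluing its sides gives a *GW annulus*. Extinction will always be part of an exceptional event.

We use the following description of the UICT [DJW; SYZ1, §3]. Let $\mathcal F_t$ be generated by the first $t$ strips. Given $\mathcal F_t$, with $Z_t=m$, the next $h$ strips have the law of a GW annulus biased by $z_h/m$. In particular, given $Z$, the UICT is $A(Z)$.

### 2.2 The lengths

For one ancestor, $\mathbb E s^{z_h}=1-(1-s)/(1+h(1-s))$. Hence $\mathbb Ee^{\lambda(z_h-1)}\le e^{Ch\lambda^2}$ for $|\lambda|\le c/h$. For $m$ ancestors and $0<\varepsilon<1$, Doob's inequality gives
$$\mathbb P\Big(\max_{t\le h}|z_t/m-1|>\varepsilon\Big)\le Ce^{-c\varepsilon^2m/h}.\tag{2.1}$$
Also $\mathbb E(z_h/m-1)^2=2h/m$. So the biased and unbiased laws are close in total variation when $h=o(m)$. By Cauchy–Schwarz, (2.1) also holds for the biased law when $h\le m$.

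In the UICT, $Z_t$ is a submartingale with mean $2t+1$, and $1/Z_t$ is a supermartingale with mean $1/(t+1)$. Maximal inequalities at dyadic times, (2.1) and Borel–Cantelli show that almost surely, for all large $t$,
$$t/\log^2t\le Z_t\le t\log^2t,\qquad Z_{t+1}/Z_t\in[1/2,2].\tag{2.2}$$

Given $Z_t$, the variable $Z_{t+1}-1$ is a sum of $Z_t+1$ independent geometric variables of mean $1$ and variance $2$. The increment of $\log Z_t$ therefore has conditional mean $1/Z_t+O(Z_t^{-3/2})$ and conditional variance $O(1/Z_t)$. The martingale strong law gives $\sum_{s<t}1/Z_s\sim\log Z_t\sim\log t$. Summing by parts,
$$\sum_{t<r}\frac{\log Z_t}{Z_t}\sim\frac12\log^2r\quad\text{almost surely}.\tag{2.3}$$

### 2.3 Two deterministic lemmas

Both lemmas use the following property of triangulations. The edges crossed by a dual path form a connected subgraph, because two edges of a triangle share a vertex. The first lemma is a form of extremal length duality [Du].

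**Lemma 2.1.** Let $w\ge0$ be edge weights on a brick, and let $\mathcal C$ be the conductance between two opposite sides. Some connected set of edges joining the other two sides has total weight at most $\|w\|_2\sqrt{\mathcal C}$. In an annulus of conductance $\mathcal C$, the same bound holds for some connected set of edges separating top from bottom.

In particular, the top-to-bottom resistance of a brick is at most its left-to-right conductance.

*Proof.* Let $f$ be the potential with boundary values $0$ and $1$, extended affinely to the triangles. For almost every $\lambda\in(0,1)$, the set $\{f=\lambda\}$ contains a curve joining the other two sides, or a separating loop in the annulus. Averaged over $\lambda$, the weight of the edges it crosses is at most $\sum w|\nabla f|\le\|w\|_2\sqrt{\mathcal C}$. For the last assertion, let $w$ be the absolute gradient of the top-to-bottom potential. ∎

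**Lemma 2.2.** Let $G$ be the voltage of a unit current from a vertex, or from a shorted level, to the grounded level $T$. Let $m_t$ and $M_t$ be the minimum and maximum of $G$ on level $t$. For levels at or above the source,
$$m_t\le R(t,T)\le M_t,\qquad M_t-m_s\le\mathcal C(s,t)\quad(s<t\le T).\tag{2.4}$$
Consequently, for $a\le b<c\le d$,
$$R(a,d)\le R(a,c)+R(b,d)+\mathcal C(b,c).\tag{2.5}$$

*Proof.* Let $f$ be the potential equal to $1$ up to level $t$ and to $0$ on level $T$. Then $\mathcal E(G,f)=1$. This pairing also equals $\mathcal C(t,T)$ times a weighted average of $G$ over level $t$. This proves the first claim.

Suppose that $J=(m_s,M_t)$ is nonempty, and take $\lambda\in J$ that is not a value of $G$. By the maximum principle, $\{G>\lambda\}$ and $\{G<\lambda\}$ are both connected. The edges between them therefore form a dual cycle, and hence a connected subgraph. The function $G-\lambda$ changes sign both within levels $\le s$ and within levels $\ge t$, so this subgraph meets both regions.

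Let $f$ now be the unit potential between levels $s$ and $t$. The sum of $|\nabla f|$ over the subgraph is at least $1$. Let $G_J$ be $G$ truncated to $\bar J$. Integrating over $\lambda$ gives
$$|J|\le\sum|\nabla f||\nabla G_J|\le\sqrt{\mathcal C(s,t)\,|J|},$$
since $\mathcal E(G_J)\le\mathcal E(G_J,G)=|J|$. This proves (2.4).

For (2.5), take level $a$ as the source and $T=d$. Then $M_c\le R(b,d)+\mathcal C(b,c)$. The first claim, applied upside down, gives $R(a,d)-M_c\le R(a,c)$. ∎

## 3. The entropy estimate

Fix a tame profile $z$ and consider $B(z)$. All constants in this section are absolute.

Build a surface $\Sigma_t$ from levels $0,\dots,t$ as follows. Make every triangle equilateral with unit sides. Thicken each level $s$ to a flat *collar* $[0,z_s]\times[0,1]$, with the neighbouring strips attached to its lower and upper sides. The result is a piecewise flat quadrilateral whose top is the upper side of collar $t$.

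For $\phi:\{0,\dots,z_t\}\to\mathbb R$, let $\Lambda_t(\phi)$ be the least Dirichlet integral of a function on $\Sigma_t$ that equals

- the linear interpolation of $\phi$ on the top,
- $\phi(0)$ on the left side and $\phi(z_t)$ on the right side.

The bottom is free. Then $\Lambda_t$ is a quadratic form. Define $\Lambda^{\rm gr}_t$ in the same way on the graph.

For $1\le i\le z_t$ put $\chi_i(j)=\mathbf 1_{j\ge i}$. The average of these functions is $\bar\chi(j)=j/z_t$. Let $X_t$ be the minimizer for $\Lambda_t(\bar\chi)$, and set
$$q_t=\Lambda_t(\bar\chi),\qquad k_t=\frac1{z_t}\sum_i\Lambda_t(\chi_i-\bar\chi),\qquad d_t=z_t\,\mathcal D_{\text{collar }t}(X_t).$$

**Lemma 3.1.** We have
$$\mathbb E q_{t+1}+\frac{\mathbb Ed_{t+1}}{2z_{t+1}}\le\mathbb Eq_t+C\,\frac{1+\mathbb Ek_t}{z_t}.$$

*Proof.* Write $m=z_t$ and $n=z_{t+1}$. Let $\phi=n^{-1}\sum_i\xi_i\chi_i$, where $(\xi_i)$ describes strip $t$. Define $Y$ on $\Sigma_{t+1}$ as follows. On $\Sigma_t$ it is the minimizer for $\Lambda_t(\phi)$. On the new collar it is $x/n$, where $x$ is the horizontal coordinate. On the triangles in between it is affine.

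On each of the $\xi_i+1$ triangles of the $i$-th group, $Y$ varies by at most $\xi_i/n$. So the expected energy of $Y$ outside $\Sigma_t$ is at most $C/m$.

We have $\phi-\bar\chi=n^{-1}\sum\xi_i(\chi_i-\bar\chi)$ and $\sum(\chi_i-\bar\chi)=0$. Exchangeability therefore gives
$$\mathbb E[\Lambda_t(\phi)\mid\Sigma_t]=q_t+\frac{\mathbb E(\xi_1-\xi_2)^2}{2n^2}\,mk_t\le q_t+\frac{Ck_t}m .$$
When $m=1$ the second term is absent.

Finally, $Y$ satisfies the same boundary conditions as $X_{t+1}$. By orthogonality, and then by restricting to the new collar,
$$\mathcal D(Y)=q_{t+1}+\mathcal D(Y-X_{t+1})\ge q_{t+1}+\frac{d_{t+1}}{2n}-\frac1n.\qquad∎$$

Let $\theta+iy$ map $\Sigma_t$ conformally onto $[0,1]\times[0,H_t]$, taking corners to corners. Then $H_t=\mathcal D(\theta)$ is the least energy of a function equal to $0$ on the left side and $1$ on the right side. Hence $H_t$ increases with $t$, and
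$$\sum_{s\le t}1/z_s\le H_t\le q_t.\tag{3.1}$$
Let $\mu_i$ be the length of the image of the $i$-th top edge.

**Lemma 3.2.** The following hold for every realization.

(a) $\Lambda_t(\chi_i)\le H_t+C\log(e/\mu_i)$.

(b) In the graph, the resistance from level $0$ to level $t$ is at most $CH_t$. The resistance from level $0$ to vertex $i$ of level $t$ is at most $C(H_t+\log(e/\mu_i))$.

(c) $\displaystyle\frac1{z_t}\sum_i\log\frac1{z_t\mu_i}\le C\sqrt{d_t}+\log(1+C/H_t)$.

*Proof.* We drop the index $t$.

(a) By reflection, the conformal map extends from the top collar to a univalent function on $\mathbb R\times(0,2)$. By Koebe's distortion theorem, $d\theta/dx$ varies by a bounded factor along each top edge. Thus $p=d\chi_i/d\theta$ is a probability density on $[0,1]$ bounded by $C/\mu_i$.

Put $p_j=\int_0^1p\cos(\pi j\theta)\,d\theta$. Separation of variables in the rectangle gives
$$\Lambda(\chi_i)=H+\frac2\pi\sum_{j\ge1}\frac{p_j^2}j\tanh(\pi jH).$$
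For $j\le1/\mu_i$ use $|p_j|\le1$. For the remaining terms use $\sum p_j^2\le C/\mu_i$.

(b) Let $f$ be a graph function vanishing on level $0$. Extend it affinely to the triangles, and make it constant on vertical segments of the collars. The extension has Dirichlet integral at most $C\mathcal E(f)$. If $V$ is constant on each of the left and right sides, Stokes' formula gives
$$\Big|\int_{\rm top}f\,dV\Big|=\Big|\int_\Sigma df\wedge dV\Big|\le C\sqrt{\mathcal E(f)\mathcal D(V)}.$$
Taking $V=\theta$ proves the first bound. For the second, let $V$ be the minimizer for $\Lambda(\chi_i)$. The left side is then $|f(i-1)+f(i)|/2$, and $|f(i)-f(i-1)|^2\le\mathcal E(f)$.

(c) Consider the holomorphic function $F=\partial_\theta X-i\partial_yX$. The function $X-x/z$ vanishes on the top and sides of the top collar. By reflection, $F$ is analytic across the top.

In the rectangle, reflect $X-\theta$ oddly in the sides and evenly in the bottom. Then $F$ becomes $2$-periodic on $\{|y|\le H\}$ and real on $\{y=0\}$. On $y=\pm H$ its real part is the density
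$$\ell=z^{-1}\,dx/d\theta>0.$$
Hence $\operatorname{Re}F>0$ throughout, and $|\arg F|<\pi/2$.

By Cauchy's theorem and symmetry, $\int_0^1\operatorname{Re}(F\log F)\,d\theta$ does not depend on $y$. On $y=0$, the function $F$ is a probability density. It is at most $1+C/H$ there, by the gradient estimate for the harmonic function $X-\theta$, which is bounded by $1$. On $y=H$,
$$\operatorname{Re}(F\log F)=\ell\log|F|-\operatorname{Im}F\,\arg F\ge\ell\log\ell-\tfrac\pi2|\operatorname{Im}F|.$$
Therefore
$$\int_0^1\ell\log\ell\,d\theta\le\frac\pi2\int_{y=H}|\operatorname{Im}F|\,d\theta+\log(1+C/H).$$
Each top edge has $\ell$-mass $1/z$. By Jensen's inequality, the left side is at least $z^{-1}\sum_i\log(1/(z\mu_i))$.

The integral on the right is conformally invariant, so it equals $\int_0^z|\partial_nX|\,dx$ in the collar coordinate. The mean value property, applied to the derivatives of the reflected $X$, bounds this by $C\int_{\rm collar}|\nabla X|\le C\sqrt d$. ∎

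**Proposition 3.3.** For every tame profile,
$$\mathbb Eq_h+\sum_{t=0}^h\frac{\mathbb Ed_t+\mathbb Ek_t}{z_t}\le C\sum_{t=0}^h\frac{\log(2z_t)}{z_t}.$$

*Proof.* We have $k_t=z_t^{-1}\sum_i\Lambda_t(\chi_i)-q_t$. By (3.1) and Lemma 3.2(a),(c),
$$k_t\le C\log(2z_t)+C\sqrt{d_t}.\tag{3.2}$$
The last term in Lemma 3.1 is therefore at most $(C'\log(2z_t)+\mathbb Ed_t/4)/z_t$. Sum over $t$, using $q_0=1/z_0$ and $d_0=1$, and absorb the terms $d_t/4$ on the left. This bounds the terms in $q$ and $d$. Then (3.2) bounds the terms in $k$. ∎

Vertex degrees are unbounded, so passing from the surface back to the graph requires a resampling argument.

**Lemma 3.4.** For deterministic $\phi$, we have $\mathbb E\Lambda^{\rm gr}_t(\phi)\le C\,\mathbb E\Lambda_t(\phi)$.

*Proof.* Let $f$ be the minimizer on $\Sigma_t$. Set $u=\phi$ on level $t$. At every other vertex, let $u$ be the mean of $f$ over the corresponding vertical segment of the collar. Then $u$ is admissible for $\Lambda_t^{\rm gr}(\phi)$.

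Call the triangles and the unit squares of the collars *cells*. The mean of $f$ on a side of a cell differs from its mean on the cell by at most $C\mathcal D_{\rm cell}(f)^{1/2}$. The same holds for the values of $f$ at the ends of a top edge, because $f$ is affine on that edge. This settles the case $t=0$, so assume $t\ge1$.

A *window* $W$ is an interval of positions in the word of one strip. Let $\widehat W$ consist of its triangles and the squares attached to them. If $W$ contains both letters, then every vertex of $W$ is an end of a horizontal edge of $W$. Chaining through cells gives
$$\mathcal E_W(u)\le C|W|^2\,\mathcal D_{\widehat W}(f).\tag{3.3}$$

*Rearranging a window.* Suppose that $W$ contains $a\ge1$ letters U and $b\ge1$ letters D. Map it, affinely on each triangle, onto the trapezoid with corners $(0,0),(a,0),(b,1),(0,1)$, sending vertices to lattice points. Each image triangle has area $1/2$ and diameter at most $|W|$. So the map changes Dirichlet integrals by a factor of at most $C|W|^2$. Its boundary values do not depend on the order of the letters.

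Two arrangements of $W$ thus define forms $\mathcal D,\mathcal D'$ on one space. They agree outside $W$, and on $W$ they are comparable within a factor $K=C|W|^4$. Their minimizers $f,f'$ satisfy
$$\mathcal D(f-f')=(\mathcal D'_W-\mathcal D_W)(f',f-f')\le K\,\mathcal D_W(f')^{1/2}\,\mathcal D(f-f')^{1/2}.$$
It follows that
$$\mathcal D_{\widehat W}(f)\le4K^3\,\mathcal D'_{\widehat W}(f').\tag{3.4}$$

*Choosing windows.* Bisect each word repeatedly, as evenly as possible, down to single letters. Call one of the resulting windows *balanced* if it contains both letters and each has frequency at least $1/4-|W|^{-1/4}$. Call it *terminal* if it is balanced but one of its halves is not. Whole words are balanced and single letters are not, so terminal windows cover every strip.

Condition on everything outside $W$ and on the letter counts in $W$. The arrangement inside is then uniform, apart from a possible fixed first letter. For large $|W|$, the threshold for a half of $W$ is lower than that for $W$ by at least $c|W|^{-1/4}$. By Hoeffding's inequality for sampling without replacement [H], the conditional probability that $W$ is terminal is at most $Ce^{-c\sqrt{|W|}}$. Together with (3.4), this gives
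$$\mathbb E\big[\mathbf 1_{W\text{ terminal}}\,\mathcal D_{\widehat W}(f)\big]\le C|W|^{12}e^{-c\sqrt{|W|}}\,\mathbb E\mathcal D_{\widehat W}(f).$$
Each cell lies in $\widehat W$ for at most two windows of any given length. Summing (3.3) over terminal windows proves the lemma. ∎

## 4. The lower bound on resistance

**Proposition 4.1.** Let $M$ be large and $h\ge M/\log^{3/2}M$. If all $z_t$ lie in $[M,2M]$, then in $A(z)$
$$\mathbb E\,\mathcal C(0,h)\le\frac{CM}{h\log M}.$$

*Proof.* We construct one function for each strip. It raises the potential by about $\log M$ and has energy about $M\log M$. We then add these functions, using martingale orthogonality.

**Step 1: one strip.** Consider a strip with $m$ letters U and $n$ letters D, and put $N=m+n$. Number its triangles by $\mathbb Z/N$, starting from a uniformly chosen one. The resulting word is a uniform arrangement.

Put $\epsilon_j=N/n$ if triangle $j$ has type D, and $\epsilon_j=-N/m$ otherwise. Then $\sum\epsilon_j=0$. A sample sum without replacement is dominated in convex order by the sum with replacement [H, Theorem 4]. Hence, for deterministic $a_j$,
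$$\Big\|\sum a_j\epsilon_j\Big\|_4\le C\Big(\sum|a_j|^2\Big)^{1/2}.\tag{4.1}$$
Define
$$\kappa(j)=\sum_{1\le k\le N/2}\frac1k\cos\frac{2\pi kj}N,\qquad g(j)=\sum_l\kappa(j-l)\epsilon_l.$$
Identify each triangle with the left end of its horizontal edge. This makes $g$ a function on the vertices of both cycles, and it does not depend on the starting triangle.

The mean of $g$ on the upper cycle minus its mean on the lower cycle is
$$\delta=\frac1N\sum_j\epsilon_jg(j)=\frac1N\sum_{1\le k\le N/2}\frac1k\Big|\sum_j\epsilon_je^{2\pi ijk/N}\Big|^2 .$$
Each squared modulus has mean $N(\mathbb E\epsilon_1^2-\mathbb E\epsilon_1\epsilon_2)\ge N$. With (4.1), this gives
$$\mathbb E\delta\ge c\log M,\qquad\|\delta\|_2\le C\log M.\tag{4.2}$$

By Parseval, $\sum_j(\kappa(j+s)-\kappa(j))^2\le Cs$. So $\|g(j+s)-g(j)\|_4\le C\sqrt s$, and dyadic chaining gives
$$\Big\|\max_{0\le j\le s}|g(j)-g(0)|\Big\|_4\le C\sum_{2^k\le s}(s2^{-k})^{1/4}2^{k/2}\le C\sqrt s .$$
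For $s\le\min(m,n)$, let $J_s$ be the first $j$ such that triangles $1,\dots,j$ include $s$ of each type. Hoeffding's inequality gives $\mathbb P(J_s>xs)\le Ce^{-cx}$. Splitting according to $\lceil J_s/s\rceil$ and applying Cauchy–Schwarz, we get
$$\mathbb E\max_{0\le j\le J_s}|g(j)-g(0)|^2\le Cs.$$

Triangle $0$ has each type with probability at least $1/3$. Rotation invariance now shows that, for fixed vertices $v,w$ of one cycle at cyclic distance $d(v,w)$,
$$\mathbb E(g(v)-g(w))^2\le C\,d(v,w).\tag{4.3}$$
The case $s=1$ shows that the expected energy of $g$ on the edges between the two cycles is at most $CM$. The chaining bound with $s=N$ gives $\mathbb E(\operatorname{osc}g)^2\le CM$.

**Step 2: extension.** Let $\Gamma(h)$ be the largest expected conductance among profiles of height $h$ with values in $[M,2M]$. It is nonincreasing in $h$. Take such a profile of height $3h$, and a strip $t\in[h,2h)$.

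Let $g^-$ be the restriction of $g$ to level $t$, minus its mean. Let $\tilde g$ be the least-energy extension of $g^-$ to levels $0,\dots,t$. Network reduction gives
$$\mathcal E(\tilde g)=\sum_{\{v,w\}}c_{vw}(g(v)-g(w))^2,$$
where the coefficients $c_{vw}\ge0$ depend only on the strips below level $t$.

Two independent uniform edges of level $t$ separate $v$ from $w$ on that cycle with probability at least $d(v,w)/m$. In the brick, the indicator of one of the two arcs they determine is $\pm(\chi_i-\chi_j)$. The corresponding minimizer vanishes on both sides, so it defines a function on the annulus. Consequently
$$\sum c_{vw}\,d(v,w)\le\frac1m\sum_{i,j}\Lambda_t^{\rm gr}(\chi_i-\chi_j).$$
We also have $m^{-2}\sum_{i,j}\Lambda_t(\chi_i-\chi_j)=2k_t$. By independence, (4.3) and Lemma 3.4, it follows that $\mathbb E\mathcal E(\tilde g)\le CM\,\mathbb Ek_t$.

Let $\psi_t^-$ be $\tilde g$ multiplied by the potential that is $0$ on level $0$ and $1$ on level $t$. Since $\|\tilde g\|_\infty\le\operatorname{osc}g$,
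$$\mathbb E\mathcal E(\psi_t^-)\le CM\big(\mathbb Ek_t+\Gamma(h)\big).$$
Define $\psi_t^+$ on levels $t+1,\dots,3h$ in the same way, upside down. Let $\psi_t$ equal $\psi_t^-$ on levels $\le t$, and $\psi_t^++\delta_t$ on levels $>t$. Then $\psi_t$ is $0$ on the bottom and $\delta_t$ on the top. On strip $t$ it equals $g$ up to a constant.

**Step 3: summation.** Extend the edge fields $\nabla\psi^\pm_t$ by zero. The field $\nabla\psi_t^-$ is linear in $g^-$, with coefficients determined by the lower strips. Rotation invariance gives $\mathbb Eg^-(v)=0$. So the fields $\nabla\psi_t^-$ are martingale differences. Likewise, the fields $\nabla\psi_t^+$ are martingale differences in the reverse order. The remaining parts of the $\nabla\psi_t$ have disjoint supports.

Proposition 3.3, applied in both directions, now gives
$$\mathbb E\,\mathcal E\Big(\sum_t\psi_t\Big)\le ChM(\log M+\Gamma(h)).$$
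Put $\Delta=\sum_t\delta_t$. Add to $\sum\psi_t$ the function equal to $(\mathbb E\Delta-\Delta)s/(3h)$ on level $s$. By independence and (4.2), this correction has expected energy at most $CM\log^2M$. The resulting function has the deterministic boundary values $0$ and $\mathbb E\Delta\ge ch\log M$. Thus, for $h\ge\log M$,
$$\Gamma(3h)\le\frac{CM}{h\log M}\Big(1+\frac{\Gamma(h)}{\log M}\Big).\tag{4.4}$$

Now take $h$ as in the statement. Put $h'=\lfloor h/9\rfloor$ and $b=M/(h'\log M)$, so that $b\le C\sqrt{\log M}$. A linear test function gives $\Gamma(h')\le4b\log M$. One application of (4.4) gives $\Gamma(3h')\le Cb(1+b)\le C\log M$. A second gives $\Gamma(9h')\le Cb$. ∎

## 5. Proof of Theorem 1

**Lemma 5.1.** Let $m$ be large, with $h(\log m)/m$ in a fixed compact subset of $(0,\infty)$. The resistance $R$ of a GW annulus of size $(m,h)$ satisfies
$$\mathbb P(R+1/R>x)\le C(x^{-3}+m^{-c}).$$
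The same holds for $R(t,t+h)$ in the UICT, given $\mathcal F_t$ with $Z_t=m$.

*Proof.* Split the initial edges into three nearly equal groups. These generate three independent GW bricks. By (2.1), outside an event of probability $Cm^{-c}$, all three profiles stay within a factor $1\pm1/3$ of their initial values.

Given such profiles, each brick has bounded expected resistance, by Lemma 2.1, Proposition 3.3 and Lemma 3.4. The resistance $R$ is at most the smallest of the three, so Markov's inequality gives the bound for $R$.

For $1/R$, condition on the profile and split the annulus into three independent annuli in series. Then apply Proposition 4.1 in the same way. Finally, the UICT bias is at most $4/3$ outside an event of UICT probability $Cm^{-c}$. ∎

Define stopping times by $t_0=0$ and $t_{i+1}=t_i+\lceil Z_{t_i}/\log(2Z_{t_i})\rceil$. By (2.2), eventually $t_{i+1}\ge t_i(1+\log^{-4}t_i)$. So $\log t_i\ge ci^{1/5}$ for large $i$, and $\sum_iZ_{t_i}^{-a}<\infty$ for every $a>0$.

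By (2.1) and conditional Borel–Cantelli, $Z$ eventually stays within a factor $1\pm1/3$ of $Z_{t_i}$ on $[t_i,t_{i+1}]$. Each such interval contributes between $c$ and $C$ to the sum in (2.3). Therefore, eventually,
$$c\log^2t_n\le n\le C\log^2t_n.\tag{5.1}$$

Let $V_i=R(t_i,t_{i+2})+\mathcal C(t_i,t_{i+1})$. Lemma 5.1 and (2.1) give, for some $a>0$,
$$\mathbb P(V_i>x\mid\mathcal F_{t_i})\le C(x^{-3}+Z_{t_i}^{-a}).$$
The truncations $V_i\wedge Z_{t_i}^{a/3}$ have bounded conditional second moments, and they eventually equal $V_i$. Apply the martingale strong law separately to even and odd $i$. This gives $\sum_{i<n}V_i\le Cn$ eventually, with $C$ deterministic.

The series law, Cauchy–Schwarz and repeated use of (2.5) give
$$\frac{n^2}{\sum_{i<n}V_i}\le\sum_{i<n}R(t_i,t_{i+1})\le R(0,t_n)\le\sum_{i<n}V_i .$$
Theorem 1 follows from (5.1) and monotonicity. ∎

## 6. Homogenization

Put $\bar r=r/\log r$. Define $\beta(r)$ to be $\log r$ times a median of the resistance of a GW annulus of size $(r,\lfloor\bar r\rfloor)$. Lemma 5.1 gives $c\log r\le\beta(r)\le C\log r$.

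**Proposition 6.1.** Suppose that $m/r$ and $h/\bar r$ stay in a compact subset of $(0,\infty)$. Then the resistance $R$ of a GW annulus of size $(m,h)$ satisfies $Rm/(h\beta(r))\to1$ in probability.

*Proof.* We show that every sequence $r\to\infty$ has a subsequence and a constant $\alpha$ such that, whenever $m\sim\ell r$ and $h\sim K\bar r$,
$$1/R\to\alpha\ell/K\quad\text{in probability}.\tag{6.1}$$
Then $\alpha>0$ by Lemma 5.1, and $\beta(r)/\log r\to1/\alpha$ along the subsequence. This implies the proposition. All limits of random quantities in this proof are in probability.

Embed the annulus with straight edges in the cylinder $(\mathbb R/\ell\mathbb Z)\times[0,K]$. Place vertex $i$ of level $t$ at $(x,y)=(\ell i/z_t,Kt/h)$. Apply (2.1) to finitely many groups of initial edges. By planarity, all rightmost upward paths become uniformly vertical, and all edges become uniformly short.

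A fixed $a\times b$ rectangle is thus approximated by a GW brick of size $(\lfloor ar\rfloor,\lfloor b\bar r\rfloor)$ inside the annulus. Disjoint rectangles arranged in rows give independent bricks, up to an event of vanishing probability.

**Step 1: crossing bounds.** There is an absolute constant $C_0$ such that whp such a brick has left-to-right conductance at most $C_0b/a$, and top-to-bottom conductance at most $C_0a/b$.

To prove the first bound, split the brick into $n$ independent narrow bricks. By Proposition 3.3 and Lemma 3.4, for large $r$ each has left-to-right conductance at most $Cnb/a$ with probability at least $1/2$. With probability at least $1-e^{-cn}$, a quarter of them do. They are in series and $n$ is arbitrary, so the bound follows.

For the second bound, condition on the profile, split into $n$ horizontal slices, and use Proposition 4.1 in the same way. This argument also applies to annuli.

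Now stack the potentials of many thin slices. This produces functions $X^0,Y^0$ on the annulus whose energies are bounded whp, with $\|X^0-x\|_\infty+\|Y^0-y\|_\infty\to0$. Here and below, an *approximation* of a linear function $p$ is a function $p+w$, with $w$ single-valued and $\|w\|_\infty\to0$. Its gradient is well defined even if $p$ is multivalued.

**Step 2: optimal approximations.** Let $p\in\{x,y,y+x,y-x\}$, and let $\delta,\eta\in\{2^{-k}\}$. On a GW brick of size $(\lfloor\delta r\rfloor,\lfloor\delta\bar r\rfloor)$, let $e^p(\delta,\eta)$ be the least energy of a function within $\eta$ of $p(i/r,t/\bar r)$. Stacking potentials shows that $e^p\le C_1\delta^2$ whp, with $C_1$ absolute.

Pass to a subsequence along which all the numbers $\delta^{-2}\mathbb E[e^p\wedge C_1\delta^2]$ converge. The limits are bounded, and monotone in $\eta$. Let $\eta\to0$, and then let $\delta\to0$ along a sequence for which limits $\alpha^p$ exist. These choices do not depend on $\ell$ or $K$. We claim:

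1. Every approximation $U$ of $p$ satisfies $\mathcal E_Q(U)\ge\alpha^p|Q|-o(1)$ for every rectangle $Q$.
2. Some approximation $U^p$ satisfies $\mathcal E(U^p)\le\alpha^p\ell K+o(1)$.

For claim 1, pack $Q$ with $(1-O(\delta))|Q|/\delta^2$ disjoint squares of side $\delta$, and consider the corresponding bricks $B$. Whp the restriction of $U$ to each $B$ is admissible after subtracting a constant. So $\mathcal E_Q(U)\ge\sum_B(e_B^p\wedge C_1\delta^2)$. This sum has asymptotic variance $O(\delta^2)$. Let $r\to\infty$, then $\eta\to0$, then $\delta\to0$.

For claim 2, cover the cylinder by $(1+O(\delta))\ell K/\delta^2$ slightly overlapping squares, continuing the annulus upward if necessary. Their bricks fall into a bounded number of independent families. Let $u_B$ be the minimizers, shifted by constants so that they lie within $\eta+o(1)$ of $p$. Take a smooth partition of unity $(\zeta_B)$ subordinate to the cover, and set
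$$U=p+\sum_B\zeta_B(X^0,Y^0)(u_B-p).$$
On each edge, $\nabla U$ is a convex combination of the $\nabla u_B$, plus an error of size at most $C_\delta(\eta+o(1))(|\nabla X^0|+|\nabla Y^0|)$. Thus
$$\mathcal E(U)^{1/2}\le\Big(\sum_Be_B^p\Big)^{1/2}+C_\delta\eta+o(1).$$
The same law of large numbers and a diagonal choice of $\eta,\delta$ prove claim 2.

Put $X=U^x$, $Y=U^y$ and $\alpha=\alpha^y$. By the two claims, the energy measures of $X$ and $Y$ converge to $\alpha^x$ and $\alpha$ times Lebesgue measure.

Apply the parallelogram law and claim 1 to $Y\pm X$, and then to $(U^{y+x}\pm U^{y-x})/2$. This gives $\alpha^{y+x}+\alpha^{y-x}=2\alpha^x+2\alpha$. So $Y\pm X$ are also optimal. By polarization, the measure $\nabla X\cdot\nabla Y$ converges to a constant $\alpha'$ times Lebesgue measure. The chain rule now gives, for smooth $\psi$ on the cylinder,
$$\mathcal E(Y,\psi(X,Y))\to\int(\alpha\,\partial_y\psi+\alpha'\partial_x\psi)=\alpha\int\partial_y\psi,\qquad\mathcal E(\psi(X,Y))\le C\int|\nabla\psi|^2+o(1).\tag{6.2}$$
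Both statements hold uniformly over bounded subsets of any finite-dimensional space of functions $\psi$.

Finally, apply claim 1 to $Y\pm\varepsilon w$ and let $\varepsilon\to0$. This shows that
$$\mathcal E(Y,w)\to0\quad\text{whenever }\|w\|_\infty\to0\text{ and }\mathcal E(w)=O_P(1).\tag{6.3}$$

**Step 3: the potential.** Let $u$ be the potential equal to $0$ on the bottom and $1$ on the top. Truncating and rescaling $Y$ gives $\mathcal E(u)\le\alpha\ell/K+o(1)$.

Let $Q$ be a fixed small square of side $s$, centred in the cylinder. Apply Step 1 and Lemma 2.1, with $w=|\nabla u|$, to four overlapping rectangles that form a frame in $3Q\setminus Q$. If the frame meets the top or bottom, use that boundary, where $u$ is constant, as one of its sides. The four crossings form a connected set enclosing $Q$. By the maximum principle, whp
$$(\operatorname{osc}_Qu)^2\le C\,\mathcal E_{3Q\setminus Q}(u).\tag{6.4}$$
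Applying this to $Q,3Q,9Q,\dots$ and summing gives $(\operatorname{osc}_Qu)^2\le C\mathcal E(u)/\log(1/s)$.

Cover the cylinder by squares of side $s$ with bounded overlap. Take a subordinate smooth partition of unity with $|\nabla\zeta_Q|\le C/s$. Set $\psi=\sum_Qu(v_Q)\zeta_Q$, where $v_Q$ is a vertex in $Q$. By (6.4), whp
$$\int|\nabla\psi|^2\le C\sum_Q(\operatorname{osc}_{3Q}u)^2\le C\mathcal E(u),\qquad\|u-\psi(X,Y)\|_\infty^2\le\frac{C\mathcal E(u)}{\log(1/s)}.$$
Let $s\to0$ sufficiently slowly with $r$. Then $\int\partial_y\psi\to\ell$. So (6.2) and (6.3) give $\mathcal E(Y,u)\to\alpha\ell$. Since $\mathcal E(Y)\to\alpha\ell K$, Cauchy–Schwarz gives $\mathcal E(u)\ge\alpha\ell/K-o(1)$. This proves (6.1). ∎

**Corollary 6.2.** In the UICT, for $0<a<b$,
$$\frac{R(\lfloor ar\rfloor,\lfloor br\rfloor)}{\beta(r)}-\int_a^b\frac{ds}{L^r_s}\to0\quad\text{in probability}.$$

*Proof.* Fix large integers $A$ and $K$. Put $h=\lfloor\bar r\rfloor$ and $s_i=\lfloor ar\rfloor+iKh$. On the event $\{r/A\le Z_{s_i}\le Ar\}$, Proposition 6.1 shows that the three quantities
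$$R(s_i,s_{i+1})-\frac{Kh\beta(r)}{Z_{s_i}},\qquad R(s_i,s_{i+1}+h)-\frac{(K+1)h\beta(r)}{Z_{s_i}},\qquad\mathcal C(s_i,s_i+h)-\frac{Z_{s_i}}{h\beta(r)}$$
tend to $0$ in probability, uniformly in $i$.

By Lemma 5.1, truncation at a small power of $r$ makes them bounded in $L^2$. Whp the truncation affects none of the $O(\log r)$ relevant indices. So the sum of these errors is $o(\log r)$ in probability.

Use the series law for the lower bound and (2.5) for the upper bound. If $L^r$ stays in $[1/A,A]$ on $[a,b+1]$, both bounds differ from $\beta(r)\sum_iKh/Z_{s_i}$ by at most $C_A(\log r)/K+o(\log r)$. This sum is a Riemann sum for the integral. Let $K\to\infty$ and then $A\to\infty$, using (1.1). ∎

## 7. The Green function and the walk

Fix an integer $N\ge1$ and put $T=Nr$. Let $G(v,\cdot)$ be the voltage of a unit current from $v$ to the grounded level $T$. The kernel $G$ is symmetric. The expected number of visits to $u$ before level $T$, starting from $v$, is $G(v,u)\deg u$. Put $\gamma_r(a)=\int_a^Nds/L_s^r$.

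**Proposition 7.1.** In probability,
$$\max_{|v|<T}\ \frac1{r^2}\sum_{|u|<T}\deg(u)\left|\frac{G(v,u)}{\beta(r)}-\gamma_r\Big(\frac{|u|\vee|v|}r\Big)\right|\to0 .$$

*Proof.* **Separated levels.** Suppose that $|v|\le s<s'\le|u|\le t'<t\le T$. Lemma 2.2 gives
$$R(t,T)-\mathcal C(t',t)\le G(v,u)\le R(s,T)+\mathcal C(s,s').\tag{7.1}$$
Choose $s,s',t',t$ from a grid whose mesh is a small fixed multiple of $r$. Near level $T$, use $G\ge0$ as the lower bound. By Corollary 6.2 and symmetry, the absolute difference in the proposition tends to $0$ uniformly over pairs with $\big||u|-|v|\big|\ge\varepsilon r$.

**Nearby levels.** We have $G(v,u)\le G(u,u)$. So it remains to bound the contributions of $G(u,u)$ and of $\gamma_r$ from any $2\varepsilon r$ consecutive levels.

Put $t_*=\lceil r^{1/4}\rceil$. Let $\mathcal A$ be the event that $Z$ is tame on $[t_*-1,T]$ and
$$Z_t\le A\sqrt{rt},\qquad\sum_{s=t}^T\frac1{Z_s}\le A(r/t)^{1/4}\qquad(1\le t\le T).\tag{7.2}$$
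Doob's and Markov's inequalities at dyadic times, with §2.2, give $\mathbb P(\mathcal A)\ge1-C/A-o(1)$. Condition on a profile in $\mathcal A$. Constants may now depend on $A$ and $N$.

By (7.2), each level $t$ contributes at most $Cr$ to $\sum\deg(u)\gamma_r(t/r)$. The levels up to $t_*$ have total degree $O(r^{7/8})$. Since $G\le T$, they are negligible.

For the other levels, apply §3 to the annulus turned upside down, with level $T$ as its bottom. Index $H_t$ and $d_t$ by the original level $t$. Proposition 3.3 and (3.1) give
$$\mathbb EH_t+\sum_{s=t}^T\frac{\mathbb Ed_s}{Z_s}\le C(r/t)^{1/4}\log r,\qquad H_t\ge c\,\frac{T-t+1}r.\tag{7.3}$$
Since $H_t$ is monotone, summing over dyadic ranges of $t$ yields
$$\max_{t_*\le t\le T}\sqrt{t/r}\,H_t=O_P(\log r).\tag{7.4}$$

For vertex $u=i$ of level $t$, put $\omega(u)=\log_+(1/(Z_t\mu_i))$. Lemma 3.2 and the inequality $\log_+(Z_t\mu_i)\le Z_t\mu_i$ give
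$$G(u,u)\le C(H_t+\log r+\omega(u)),\qquad\sum_{|u|=t}\omega(u)\le Z_t\big(1+C\sqrt{d_t}+\log(1+C/H_t)\big).$$
By Cauchy–Schwarz, (7.2) and (7.3),
$$\mathbb E\sum_{s=t}^{2t\wedge T}Z_s\sqrt{d_s}\le Ct^{9/8}r^{7/8}\sqrt{\log r}.$$
Also $\sum_tZ_t\log(1+C/H_t)\le Cr^2$. Hence $\mathbb E\sum_u\omega(u)\le Cr^2\sqrt{\log r}$.

To include the degrees, charge each horizontal edge to its left end and every other edge to its upper end. Let $\deg^*u$ be the number of edges charged to $u$. The quantity $G(u,u)$ changes by at most $1$ along an edge. So it suffices to bound sums of $\deg^*(u)(2G(u,u)+1)$.

Level $t$ carries total charge at most $4Z_t$. Moreover, $\omega(u)$ depends only on the strips above $u$, while $\deg^*u$ depends only on the strip below and has mean at most $4$. Combining these facts with (7.2) and (7.4),
$$\max_I\sum_{|u|\in I}\deg(u)G(u,u)\le\varepsilon\,O_P(r^2\log r)+O_P(r^2\sqrt{\log r}).$$
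The maximum is over all intervals $I$ of at most $2\varepsilon r+1$ levels. Let $r\to\infty$, then $\varepsilon\to0$, then $A\to\infty$. ∎

### Proof of Theorem 2

We use the following criterion [EK, Theorems 1.6.5 and 4.2.12]. Let $P_r$ be Markov kernels, let $\eta_r$ map their state spaces to a compact metric space, and let $n_r\to\infty$. Suppose that for every $f$ in the domain of a Feller generator $\mathcal L$ there are functions $f_r$ with
$$\|f_r-f\circ\eta_r\|_\infty\to0,\qquad\|n_r(P_r-I)f_r-(\mathcal Lf)\circ\eta_r\|_\infty\to0.$$
Then the projected chains, sped up by $n_r$, converge in $D[0,\infty)$ to the Feller process, provided their initial laws converge.

Pass to a subsequence and use Skorokhod's representation. We may then assume that, almost surely, $L^r\to L$ locally uniformly, the convergence in Proposition 7.1 holds, and (7.2) holds with a finite random $A$.

Take the walk stopped at level $T$, with $\eta_r(v)=|v|/r$ and $n_r=6r^2\beta(r)$. Level $t\ge1$ has total degree $Z_{t-1}+4Z_t+Z_{t+1}=6Z_t+o(r)$. Proposition 7.1 and dominated convergence therefore give, for $\phi\in C[0,N]$,
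$$\max_v\Big|\frac1{n_r}\sum_uG(v,u)\deg(u)\,\phi(\eta_r(u))-\mathcal G\phi(\eta_r(v))\Big|\to0,\tag{7.5}$$
where
$$\mathcal G\phi(a)=\int_0^N\Big(\int_{a\vee b}^N\frac{ds}{L_s}\Big)\phi(b)\,L_b\,db .$$
This is the Green operator of $\mathcal L$ killed at $N$.

The diffusion stopped at $N$ is Feller on $[0,N]$. If $f$ is in its domain and $\phi=-\mathcal Lf$, then $\phi(N)=0$ and $f=f(N)+\mathcal G\phi$. Let $f_r$ be $f(N)$ plus the discrete term in (7.5). Then $\|f_r-f\circ\eta_r\|_\infty\to0$, and $n_r(P_r-I)f_r=-\phi\circ\eta_r$ exactly. The criterion gives convergence of the stopped processes. The limit does not explode, so letting $N\to\infty$ proves the first assertion.

For the eigenvalues take $N=1$. By Schur's test and Proposition 7.1, the operator $(n_r(I-P))^{-1}$ on $\ell^2(\deg)$ is within $o(1)$ in norm of the operator with kernel $(6r^2)^{-1}\gamma_r((|u|\vee|v|)/r)$. The latter acts only through level averages. Viewed on $L^2(0,1)$, its symmetrized kernel converges to $\sqrt{L_aL_b}\int_{a\vee b}^1ds/L_s$. The convergence holds in Hilbert–Schmidt norm by (7.2), so the eigenvalues converge. ∎

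### Proof of Theorem 3

Take $r=\lceil\sqrt{n/\log n}\rceil$, so that $n$ is of order $r^2\beta(r)$.

**Displacement.** The assertion about $|S_n|$ follows from Theorem 2, since the limiting diffusion is positive at positive times.

**Return probability.** Put $p_n(u)=P^n(\rho,u)/\deg u$ and $a=p_{2n}(\rho)$. By Cauchy–Schwarz,
$$a\ge P^n(\rho,\{|u|\le Ar\})^2\Big/\sum_{|u|\le Ar}\deg u.$$
So $1/a=O_P(r^2)$, by Theorem 2.

For the upper bound let $f=p_{2n}+p_{2n+1}$. Then $a\le f(\rho)$. With norms in $\ell^2(\deg)$, the spectral theorem gives
$$\|(I-P)f\|_2\le C\sqrt a/n,\qquad\mathcal E(f)\le Ca/n.$$
Take $T=2r$. Write $f=f_0+f_1$ on levels $\le T$, where $f_0(v)=\sum_uG(v,u)\deg(u)(I-P)f(u)$. Then $f_1$ is harmonic below level $T$, and $\mathcal E(f_1)\le\mathcal E(f)$.

By Lemma 2.1, the maximum principle and Corollary 6.2, the oscillation of $f_1$ on the ball $\{|v|\le r\}$ is at most $\sqrt{\mathcal C(r,2r)\mathcal E(f)}=O_P(\sqrt a/r)$.

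By (7.5), the Green operator has norm $O_P(r^2\log r)$. So the degree-weighted mean of $f_0$ on the ball is $O_P(\sqrt a/r)$.

It remains to bound $f_0(\rho)$. For $t\ge t_*$ and $2t\le|u|\le 4t\wedge T$, Lemma 2.2, Lemma 3.2(b), (7.2) and (7.4) give, uniformly,
$$G(\rho,u)\le R(t,T)+\mathcal C(t,2t)\le O_P(\log r)\sqrt{r/t}.$$
Here $\mathcal C(t,2t)$ is bounded using a linear test function. On lower levels use $G(\rho,u)\le R(0,T)=O_P(\log^2r)$. Summing over dyadic ranges gives $\|G(\rho,\cdot)\|_2=O_P(r\log r)$. Hence $f_0(\rho)=O_P(\sqrt a/r)$.

The degree-weighted mean of $f$ on the ball is $O_P(r^{-2})$. Combining these four bounds,
$$a\le O_P(r^{-2})+O_P(\sqrt a/r).$$
So $a=O_P(r^{-2})$, as required.

**Diameter.** Take $h=\lceil r/\sqrt{\log r}\rceil$. The annulus between levels $r-h$ and $r$ has $O_P(rh)$ edges. By (1.1) and Proposition 4.1, its conductance is $O_P(r/(h\log r))$. Lemma 2.1 with $w=1$ gives a connected separating set with $O_P(r/\sqrt{\log r})$ edges. Every vertex of level $r$ is within distance $h$ of this set, along a downward path. ∎
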